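# On the Homflypt skein module of toroidal 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k=\mathbb Q(v,s)$, and let $S(M)$ be the Homflypt skein module of an oriented 3-manifold $M$ over $k$. We compute $S(M)$ for every $M$ that is glued along tori from hyperbolic pieces of finite volume. The answer is the tensor product of a polynomial ring, whose variables are the loops missing the tori, with a sum of explicit projective modules over products of Calogero–Moser spaces. The sum is indexed by systems of geodesics joining the cusps. We also determine all the relative skein modules of the thickened torus. As consequences, the skein module of a union of pieces injects into $S(M)$, and Dehn twists along tori act trivially on the skein module of any oriented 3-manifold.

## 1. Introduction

P. Gilmer and J. Zhong [GZ1], [GZ2] determined the effect of an essential sphere on the Homflypt skein module over a field of rational functions. The module of $S^1\times S^2$ is one-dimensional, and a connected sum gives a tensor product. After spheres, a 3-manifold is decomposed along tori. We compute the effect of these tori when the pieces are hyperbolic.

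Put $k=\mathbb Q(v,s)$, $z=s-s^{-1}$, $\delta=(v^{-1}-v)/z$ and $[d]=(s^d-s^{-d})/z$.

**Definition 1. The Homflypt skein module.** Let $Y$ be an oriented 3-manifold and $X$ a finite set of signed framed points in $\partial Y$. A *tangle* is a compact framed oriented 1-submanifold with boundary $X$. The vector space $S(Y,X)$ is spanned over $k$ by the isotopy classes of tangles, subject to
$$L_+-L_-=zL_0,\qquad (L\text{ with a positive twist})=v^{-1}L,\qquad L\sqcup O=\delta L .$$
We write $S(Y)$ when $X$ is empty.

These are the relations of [GZ1] with $x=1$. Corollary 3 returns to the variable $x$.

The calculation of the Homflypt skein module of each 3-manifold is Problem 4.8 of [Oh]. The answer is known for the solid torus [Tu], [HK], for thickened surfaces [Pr] and for lens spaces [Co], [GM], [Ka]. E. Kalfagianni and X.-S. Lin [KL] constructed power series invariants in atoroidal and Seifert fibered rational homology spheres. U. Kaiser [Ka] presented a completion of the skein module, with relations coming from essential singular tori, and proved linear independence of the expected basis in the aspherical atoroidal case. He left generation of the uncompleted module open, even for hyperbolic manifolds. We know of no earlier computation for a closed manifold glued along tori from hyperbolic pieces.

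We begin with the thickened torus. Let $T=\mathbb R^2/\mathbb Z^2$, and let $X_{a,b}\subset T$ consist of $a$ upward and $b$ downward points. Write $X_a=X_{a,a}$. These are the objects of the skein category $\mathcal C$, whose morphism spaces are the relative skein modules of $T\times I$. Let $B_a$ be the quotient of $\operatorname{End}(X_a)$ by the span of the morphisms factoring through $X_i$ with $i<a$.

Each nonzero $g\in\mathbb Z^2$ is represented by a standard knot $A_g$, described in section 4. For a finite multiset $\mathbf g$ of such classes, $A_{\mathbf g}$ is the product of these knots in a fixed order.

Let $H_a$ be the group algebra of the $a$-strand braid group of $T$, modulo $\sigma_i-\sigma_i^{-1}=z$. This is the double affine Hecke algebra of $GL_a$ at $q=1$. Its center $Z_a$ is the ring of functions on a Calogero–Moser space of dimension $2a$ (see section 3). Put
$$W_a=H_a\otimes_{Z_a}H_a^{op},\qquad W_0=k .$$

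**Theorem 1.** *(i) If $a\ne b$, the identity of $X_{a,b}$ is zero.*

*(ii) The braids span a subalgebra of $B_a$ isomorphic to $W_a$, and $B_a$ is a free left $W_a$-module with basis $\{A_{\mathbf g}\}$.*

Here a positive crossing of upward strands is $\sigma_i\otimes1$, and a positive crossing of downward strands is $1\otimes(-\sigma_i^{-1})$. The proof is in section 4. Proposition 6.2 extends the result to all morphism spaces of $\mathcal C$. Double affine Hecke algebras have appeared before in the skein theory of the torus, in the work of Morton and Samuelson [MS] and, for a fixed group $GL_N$ or $SL_N$, of Gunningham, Jordan and Vazirani [GJV].

Now let $M$ be a compact oriented 3-manifold with empty or toral boundary. Suppose that $\mathcal T=T_1\cup\dots\cup T_r$ is a union of disjoint tori such that the interior $N$ of $M\setminus\mathcal T$ has a complete hyperbolic metric of finite volume. Let $\Pi$ consist of the oriented closed geodesics of $N$, including multiple covers, and the nonzero first homology classes of the individual tori in $\mathcal T\cup\partial M$. Let $k[\Pi]$ be the polynomial ring on this set.

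**Definition 2. Balanced systems of cords.** A *cord* is an oriented geodesic of $N$ whose two ends run out cusps. A *system* $\mathbf n$ is a finite multiset of cords, with multiplicities $n_c$. It is *balanced* if, for each $j$, there is a number $a_j$ such that exactly $a_j$ cords begin and $a_j$ cords end on each of the two sides of $T_j$.

The finite Hecke algebra acts on $W_a$ in four commuting ways, by attaching crossings at the top or bottom of the upward or downward strands. For a balanced system, these actions correspond to the four groups of cord ends at $T_j$. Order each group so that the copies of a cord are adjacent. A positive crossing of two adjacent copies of a cord can be placed at either end of that cord. This gives two operators $\sigma',\sigma''$ on $W_{a_1}\otimes\dots\otimes W_{a_r}$. Define
$$W(\mathbf n)=\big(W_{a_1}\otimes\dots\otimes W_{a_r}\big)\Big/\sum\operatorname{im}(\sigma'-\sigma'').$$

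**Proposition 1.1.** *$W(\mathbf n)$ is a projective module over $Z_{a_1}\otimes\dots\otimes Z_{a_r}$ of rank $\prod_j(a_j!)^4\big/\prod_c n_c!$.*

Let $F_m\subset S(M)$ be spanned by the links meeting $\mathcal T$ transversally in at most $m$ points, and put $F_{-1}=0$.

**Theorem 2.** *For every $m\ge0$,*
$$F_m/F_{m-1}\;\cong\;k[\Pi]\otimes\bigoplus_{\mathbf n}W(\mathbf n),$$
*where $\mathbf n$ runs over the balanced systems of $m$ cords. Hence*
$$S(M)\;\cong\;k[\Pi]\otimes\bigoplus_{\mathbf n\ \mathrm{balanced}}W(\mathbf n).$$

The first isomorphism joins the cords by braids in $\mathcal T\times I$ and adds the closed curves named by a monomial in $\Pi$. The second depends on a choice of lifts. We prove Theorem 2 in section 6, using the relative skein module of $N$, which is computed in section 5.

For example, let $M$ be the splice of two hyperbolic knots. Take one cord in each knot exterior. The homotopy classes of knots following these two cords have four integer parameters, which record the twisting at the two passages through the torus. Their contribution to $S(M)$ is $W_1=k[\mathbb Z^2]$, so two of the parameters survive. Two distinct cords on each side contribute the sections of a bundle of rank $16$ on the four-dimensional Calogero–Moser space.

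**Corollary 1.** *If $M'\subset M$ is a union of pieces, including all the tori between them, then $S(M')\to S(M)$ is injective. If $r\ge1$, then $F_m\neq S(M)$ for every $m$.*

**Corollary 2.** *Let $T$ be an embedded torus in any oriented 3-manifold $Y$. Every link having nonzero intersection number with $T$ vanishes in $S(Y)$. Every Dehn twist along $T$ acts on $S(Y)$ as the identity.*

**Corollary 3.** *In each torsion class of $H_1(M)$, Theorem 2 also computes the module of [GZ1] over $\mathbb Q(x,v,s)$ and the unframed Homflypt skein module over $k$. For a rational homology sphere it computes the whole of both.*

*Remark.* The coordinates of a link in a basis supplied by Theorem 2 are Homflypt rational functions for links in $M$. We do not treat Seifert fibered pieces, and we do not determine the torsion over smaller rings.

## 2. Homotopies of tangles

### 2.1. Motivation

The skein relation compares homotopic tangles up to multiples of $z$. We therefore work over a ring in which $z$ is small. Put $\nu=(v-1)/(s-1)$ and
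$$\mathcal O=\mathbb Q(\nu)[s]_{(s-1)} .$$
This is a discrete valuation ring with fraction field $k$, uniformizer $z$ and residue field $\mathbb Q(\nu)$. Modulo $z$ we have $v\equiv1$, $[d]\equiv d$ and $\delta\equiv-\nu$. Write $S^\circ$ for skein modules over $\mathcal O$, so that $S=S^\circ\otimes k$.

A *homotopy* of tangles is a path of smooth maps of a 1-manifold, fixed near its endpoints. Framings are ignored. Homotopic tangles are congruent modulo $zS^\circ$.

### 2.2. Generators

Let $Y$ be compact. Length will mean either Riemannian length or, when $Y=T\times I$, the length of the projection to the flat torus $T$.

**Lemma 2.1.** *Let $V\subset S^\circ(Y,X)$ be a submodule. Suppose that every tangle of length $<\ell$ is homotopic, through maps of length $<\ell$, to a tangle in $V$. Then every tangle of length $<\ell$ lies in $V$.*

*Proof.* Let $F$ be the span of the tangles of length $<\ell$. Cut $Y$ into balls, using a triangulation in the first case and two vertical annuli in the second. Average over a compact family of small isotopies fixing $X$, as in Crofton's formula. This shows that each tangle of length $<\ell$ is isotopic to one which misses the edges and meets the faces in a bounded number of points. A relative skein module of a ball is generated by finitely many descending tangles. So $F$ lies in a finitely generated module, and is itself finitely generated.

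The smoothings that occur in a generic homotopy through maps of length $<\ell$ can be taken to have length $<\ell$. Hence $F\subset V+zF$. Nakayama's lemma gives $(F+V)/V=0$. ∎

### 2.3. Linear independence

The method here is the integration of singular link invariants of [Li], [KL] and [Ka]. We need a relative version.

Suppose the components of $Y$ are aspherical. Let $\Sigma\subset\partial Y$ be a union of $\pi_1$-injective tori, with a fixed collar. A tangle is *degenerate* if, after isotopy, it meets the inner boundary of the collar of some torus $T\subset\Sigma$ transversally in fewer than $\#(X\cap T)$ points. Let $\bar S^\circ(Y,X)$ and $\bar S(Y,X)$ be the quotients by the degenerate tangles.

An arc is *peripheral* if it is homotopic into $\Sigma$ relative to its ends. A tangle has a peripheral arc exactly when it is homotopic to a degenerate tangle. A tangle is *essential* if it has no peripheral arc and no null-homotopic closed component.

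Let $U$ be a free $\mathcal O$-module, and let $f:\bar S^\circ(Y,X)\to U/z^nU$ be linear, where $n\ge0$. Let $\Lambda(L)$ be the set of lifts of $f(L)$ to $U/z^{n+1}U$. We *transport* lifts along a generic homotopy by three rules:

- A framed isotopy leaves the lift unchanged.
- Adding a positive twist multiplies it by $v^{-1}$.
- Passing from $L_-$ to $L_+$ adds $zf(L_0)$.

Since $v\equiv1$, transport is an isomorphism of torsors over $z^nU/z^{n+1}U$.

**Lemma 2.2.** *Transport is unchanged when the homotopy is deformed with its ends fixed.*

*Proof.* In a generic two-parameter family, the maps with one double point form arcs. The other singular maps are isolated, and have either two double points or one cusp. In the first case the two crossing changes commute, because
$$f(L_{+0})-f(L_{-0})=zf(L_{00})=f(L_{0+})-f(L_{0-}).$$
In the second case a negative curl becomes a positive curl. The two ways of transporting a lift $y$ agree, because $vy+z\delta y=v^{-1}y$. ∎

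A self-homotopy of $L$ therefore acts on $\Lambda(L)$ by a translation, its *monodromy*. Monodromy is a homomorphism to a $\mathbb Q$-vector space, and does not depend on the base point in the homotopy class. It vanishes as soon as it vanishes on a subgroup of finite index, so we may ignore permutations of components.

Spaces of arcs with fixed ends have contractible components. The fundamental group of the free loop space at $g$ is the centralizer $C(g)$. The element $g$ is represented by rotating the circle, which has no monodromy. So for essential $L$ it is enough to examine the groups $C(g)/\langle g\rangle$ of its closed components.

**Lemma 2.3.** *Suppose we are given a family of pairs $(L,y)$, with $L$ essential and $y\in\Lambda(L)$, in which every essential homotopy class occurs. Suppose that transport along every homotopy between members of the family preserves the given lifts. Then $f$ has a linear lift $f':\bar S^\circ(Y,X)\to U/z^{n+1}U$ with $f'(L)=y$ for all the pairs.*

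*Proof.* We first show that transport between degenerate tangles takes $0$ to $0$. Call a tangle *sorted* if its peripheral arcs lie in the collar, its closed components miss the collar, and its other arcs meet the collar only in end segments.

A degenerate tangle can be sorted without increasing its number of intersections with the torus that shows it to be degenerate. First push out of that collar all pieces not attached to $\Sigma$, and then pull in the peripheral arcs. Moreover, a homotopy between sorted tangles can be deformed, one component at a time, into a homotopy through sorted maps. This uses asphericity and $\pi_1$-injectivity. All smoothings in these homotopies are degenerate, which proves the claim.

On tangles with a peripheral arc, define $f'$ by transporting $0$ from a degenerate tangle. Any other tangle is homotopic to $L\sqcup O^m$ with $(L,y)$ in the family, and there we transport $\delta^my$. This is well defined. Indeed, by asphericity a homotopy between two such tangles can be deformed so that the $m$ circles remain small, and by general position they then meet nothing. By construction $f'$ satisfies the skein relations and kills the degenerate tangles. ∎

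## 3. Preliminaries for power sums and double affine Hecke algebras

Apart from Lemma 3.1 and the proof of Proposition 1.1, this section recalls the work of others.

### 3.1. The solid torus

For $i+j=d-1$, let $A_{i,j}$ be the closure of the $d$-strand braid $\sigma_{d-1}^{-1}\cdots\sigma_{i+1}^{-1}\sigma_i\cdots\sigma_1$. These $d$ knots are homotopic. Put $A_d=A_{d-1,0}$. Every closed $m$-strand braid is a $\mathbb Z[z]$-linear combination of monomials $A_{d_1}\cdots A_{d_j}$ with $\sum d_i=m$ [Tu], [HK].

By a theorem of A. Aiston, the $d$th power sum is $P_d=[d]^{-1}\sum_{i+j=d-1}A_{i,j}$; see [M2]. Consider a thickened annulus with one arc joining its two boundary circles. Let $\xi^d$ be the arc which also winds $d$ times in the direction of $P_d$. H. Morton [M1, Theorem 4.2] proved that the two positions of $P_d$, on either side of the straight arc, satisfy
$$P_d^{\rm after}-P_d^{\rm before}=\pm z[d]\,\xi^d. \tag{3.1}$$
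The sign is independent of $d$. Rotation about the core shows that it changes when the arc is reversed.

This relative skein module has a monomial basis [GZ1, Theorem 5]. The proof that the monomials span never divides by $z$, so the module is also free over $\mathcal O$.

### 3.2. The algebra $H_a$

Place the $a$ points on a segment in the direction $(0,1)$, inside a small disc $D$ about the origin. Let $\xi_i$ move the $i$th point once around $T$ in the direction $(1,0)$. The $\xi_i$ commute, and their symmetric polynomials are central in $H_a$.

The same presentation over $\mathcal O$ defines an algebra $H_a^\circ$. It is a free $\mathcal O$-module by Cherednik's basis theorem [Ch]. Its reduction modulo $z$ is the group algebra of $(\mathbb Z^2)^a\rtimes S_a$.

We use the following results of A. Oblomkov [Ob], valid for complex $s$ that is not a root of unity.

1. $\operatorname{Spec}Z_a$ is the smooth irreducible variety
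$$\{(Q,R)\in GL_a^2:\operatorname{rank}(sQR-s^{-1}RQ)=1\}/\text{conjugation},$$
of dimension $2a$.
2. $H_a$ is the endomorphism algebra of a projective $Z_a$-module of rank $a!$.
3. Each fiber of this module is a regular representation of the finite Hecke algebra $\mathcal H_a$.

They apply to us after embedding $k$ in $\mathbb C$. In particular $H_a$ is an Azumaya algebra over $Z_a$, so $W_a=\operatorname{End}_{Z_a}(H_a)$.

Let $W_a^\circ$ be the image of $H_a^\circ\otimes (H_a^\circ)^{op}$ in $W_a$.

**Lemma 3.1.** *$W_a^\circ$ is $\mathcal O$-free. Moreover $W_a^\circ/zW_a^\circ=W_a^{\mathbb Q}\otimes_{\mathbb Q}\mathbb Q(\nu)$, where $W_a^{\mathbb Q}$ is the $\mathbb Q$-span of the pairs of braids.*

*Proof.* Finitely many braids generate $H_a$ over $Z_a$. Evaluation on them embeds $W_a^\circ$ in a sum of copies of $H_a^\circ$, so it is free. The definition of $W_a^\circ$ does not involve $v$. It is therefore obtained by flat base change from the same construction over $\mathbb Q[s]_{(s-1)}$. ∎

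For a system of cords, put $\mathcal H_{\mathbf n}=\bigotimes_c\mathcal H_{n_c}$ and $\mathcal H^e_{\mathbf n}=\mathcal H_{\mathbf n}\otimes\mathcal H_{\mathbf n}^{op}$. Imposing the relations $\sigma'=\sigma''$ means tensoring over $\mathcal H_{\mathbf n}^e$ with $\mathcal H_{\mathbf n}$. The quantum integers are units of $\mathcal O$, so $\mathcal H_{\mathbf n}$ is a product of matrix algebras over $\mathcal O$. Thus
$$\mathcal H_{\mathbf n}\text{ is a direct summand of the }\mathcal H^e_{\mathbf n}\text{-module }\mathcal H^e_{\mathbf n}. \tag{3.2}$$

*Proof of Proposition 1.1.* By (3.2), $W(\mathbf n)$ is a summand of the projective module $\bigotimes W_{a_j}$. By Oblomkov's results, each geometric fiber of $W_a$ is free of rank one over the tensor product of the four finite Hecke algebras. So a fiber of $\bigotimes W_{a_j}$ is free over $\mathcal H^e_{\mathbf n}$ and has dimension $\prod(a_j!)^4$. Tensoring with $\mathcal H_{\mathbf n}$ divides this dimension by $\prod n_c!$. ∎

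## 4. Proof of Theorem 1

Place the points of $X_{a,b}$ on the segment in $D$, and frame braids by a constant horizontal vector field. Let $\xi_i$ be the braid whose $i$th strand, followed along its orientation, runs once in the direction $(1,0)$.

Put $P_d$ along a circle of direction $(1,0)$, and translate it once around $T$ in the direction $(0,1)$. It crosses each vertical strand once and returns to its starting position. By (3.1), in $\operatorname{End}(X_{a,b})$ we have
$$\sum_{i\ \rm up}\xi_i^d=\sum_{i\ \rm down}\xi_i^d\qquad(d\ge1). \tag{4.1}$$
A similar calculation, with a base string, appears in [MS].

The $\xi_i$ commute. By Newton's identities, the upward and downward families have the same elementary symmetric functions. If $a\ne b$, the function of degree $\max(a,b)$ is invertible for one family and zero for the other. This proves (i). If $a=b$, we obtain
$$\prod_{i\ \rm up}\xi_i\prod_{i\ \rm down}\xi_i^{-1}=1. \tag{4.2}$$

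For each primitive $g_0\in\mathbb Z^2$, choose an orientation preserving diffeomorphism $\varphi$ of $T$ which fixes $D$ pointwise and takes the class $(1,0)$ to $g_0$. For $g=dg_0$ with $d\ge1$, let $A_g$ be the image under $\varphi$ of $A_d$, placed along a circle of direction $(1,0)$ missing $D$. Put
$$p_g=\varphi\Big(\sum_i\xi_i^d\Big)\in Z_a .$$

Contracting $D$ radially identifies the skein modules for all small radii $\rho$. A tangle has *size at most $\lambda$* if it has representatives whose projections to $T$ have length at most $\lambda+o(1)$ as $\rho\to0$. Every tangle has finite size.

Each component of a tangle has a class $g\in\mathbb Z^2$. The *weight* of the tangle is the sum of the Euclidean lengths $|g|$. A tangle is *taut* if its size is at most its weight. Perturbing straight curves gives a taut tangle in every homotopy class. We may take $\varphi$ to be linear outside a disc of radius $O(\rho)$, so $A_g$ and $\varphi(\xi_i^d)$ are taut.

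**Lemma 4.1.** *Choose a taut tangle in each homotopy class without null-homotopic closed components. A tangle of size at most $\lambda$ is an $\mathcal O$-linear combination of chosen tangles of weight at most $\lambda$. The same holds for braids in $H_a^\circ$.*

*Proof.* Only finitely many of these classes have weight below a given bound. Choose $\ell>\lambda$ such that no weight lies in $(\lambda,\ell]$. For small $\rho$, the given tangle and the chosen tangles of weight at most $\lambda$ have length $<\ell$. Also, every tangle of length $<\ell$ has weight at most $\lambda$.

Length is convex along linear homotopies in $T$. So each tangle of length $<\ell$ is homotopic, through maps of length $<\ell$, to a chosen tangle together with small circles. Apply Lemma 2.1.

The argument for braids is the same. Here finite generation holds because a braid crossing the two annuli a bounded number of times is a product of boundedly many elementary loops and braids in a disc. ∎

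For $i\le a$, choose $a-i$ disjoint pairs of oppositely oriented points of $X_a$, and a class in $\mathbb Z^2$ for each pair. For each such choice fix a taut tangle $u:X_i\to X_a$ without closed components. It joins the pairs by arcs of the chosen classes, and joins the other points in order to $X_i$ by arcs of class $0$. Call these tangles *cup diagrams*, and denote their set by $\mathcal U(i,a)$. Let $u^*:X_a\to X_i$ be the reflection of $u$ with its orientations reversed.

Every homotopy class in Lemma 4.1 contains a taut tangle $u\,\beta A_{\mathbf g}\,u'^*$ with $\beta$ a braid. Hence
$$\text{the tangles } u\,\beta A_{\mathbf g}\,u'^* \text{ span }\operatorname{Hom}(X_b,X_a),\text{ already over }\mathcal O. \tag{4.3}$$

**Lemma 4.2.** *The elements $p_g$ generate $Z_a$.*

*Proof.* The chosen taut braids span $H_a^\circ$ and are independent modulo $z$, so they form a basis. Let $Z^\lambda$ be the set of central elements in the $\mathcal O$-span of those of weight at most $\lambda$. By Lemma 4.1, it contains each product $p_{g_1}\cdots p_{g_j}$ with $\sum|g_i|\le\lambda$.

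Modulo $z$, an element of $Z^\lambda$ is central in the group algebra of $(\mathbb Z^2)^a\rtimes S_a$. It is therefore a combination of $S_a$-orbit sums of elements $(g_1,\dots,g_a)$ of weight at most $\lambda$. Such an orbit sum is a rational combination of products of power sums, indexed by the sums of the $g_i$ over the blocks of a set partition. (We put $p_0=a$.) By the triangle inequality these are among the products above.

So those products span $Z^\lambda$ modulo $Z^\lambda\cap zH_a^\circ=zZ^\lambda$. Nakayama's lemma finishes the proof. ∎

Smoothing a crossing between oppositely oriented strands of a braid gives zero in $B_a$. So the class of a braid in $B_a$ depends only on its upward and downward parts. Reflect the downward part in the middle level of $T\times I$, and multiply it by the sign of its permutation. This identifies the Hecke quotient of the downward braid group with $H_a^{op}$, and takes each downward $\xi_i$ to the corresponding $\xi_i\in H_a$.

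We obtain a homomorphism $H_a\otimes H_a^{op}\to B_a$. Applying $\varphi$ to (4.1) shows that it kills $p_g\otimes1-1\otimes p_g$. By Lemma 4.2 it factors through $W_a$. By (4.3), the map
$$\bigoplus_{\mathbf g}W_a\,e_{\mathbf g}\longrightarrow B_a,\qquad we_{\mathbf g}\mapsto wA_{\mathbf g} \tag{4.4}$$
is onto. Here the $e_{\mathbf g}$ are formal basis elements.

**Lemma 4.3.** *The map (4.4) is injective.*

*Proof.* Take $Y=T\times I$ and $\Sigma=T\times\{1\}$, so that $\bar S=B_a$. Let $U=\bigoplus W_a^\circ e_{\mathbf g}$. Starting with $f_0=0$, we construct compatible linear maps $f_n:\bar S^\circ\to U/z^nU$ such that
$$f_n(\beta A_{\mathbf g})=\beta e_{\mathbf g}\quad\text{for all braids }\beta .$$

Given $f_n$, we apply Lemma 2.3 to the pairs $(\beta A_{\mathbf g},\beta e_{\mathbf g})$. A homotopy between two of these tangles can be deformed into a level preserving homotopy of $\beta$, followed by a self-homotopy. The first preserves the lifts. At a crossing of parallel strands this is the Hecke relation. At a crossing of opposite strands, the element of $W_a^\circ$ is unchanged and the smoothing is degenerate.

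It remains to compute the monodromy of a closed component of class $g=dg_0$. Modulo torsion, $\mathbb Z^2/\langle g\rangle$ is generated by translation once around $T$ in a direction complementary to $g_0$. Let $\theta$ be the monodromy of this loop. We may compute it at any of the $d$ base points
$$\beta\,\varphi(A_{i,j})\,A_{\mathbf g'},\qquad i+j=d-1,$$
where $\mathbf g'$ is $\mathbf g$ with one copy of $g$ removed. We use the translation of (4.1), carried over by $\varphi$.

The passage of $A_{i,j}$ across the $t$th strand takes place in a solid torus which meets the rest of the tangle in one arc. It adds $zf_n(y_{i,j})$ to the lift, where $y_{i,j}$ is the signed sum of the smoothings. In the relative skein module of this solid torus,
$$zy_{i,j}=A_{i,j}^{\rm after}-A_{i,j}^{\rm before}.$$
That module is $\mathcal O$-free, so (3.1) gives $\sum y_{i,j}=\pm[d]^2\xi_t^d$. The right side is a multiple of a braid, on which $f_n$ is known. Summing over the strands, we find
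$$d\,\theta=\pm z[d]^2\,\beta\,(p_g\otimes1-1\otimes p_g)\,e_{\mathbf g'}=0 .$$
Thus $f_{n+1}$ exists.

In the limit we obtain a map $B_a\to\hat U\otimes k$, where $\hat U$ is the $z$-adic completion. Its composite with (4.4) is the natural map $U\otimes k\to\hat U\otimes k$. This is injective because $U$ is free. ∎

This proves Theorem 1. Let $B_a^\circ\subset B_a$ be the $\mathcal O$-span of the tangles. By (4.3) it equals $\bigoplus W_a^\circ A_{\mathbf g}$. Lemma 3.1 now gives
$$B_a^\circ\text{ is $\mathcal O$-free, and }\ B_a^\circ/zB_a^\circ=B_a^{\mathbb Q}\otimes_{\mathbb Q}\mathbb Q(\nu), \tag{4.5}$$
where $B_a^{\mathbb Q}$ is the $\mathbb Q$-span of the essential tangles.

*Proof of Corollary 2.* The first assertion is Theorem 1(i). Choose coordinates in which the Dehn twist is a power of the twist in the direction $(1,0)$. The latter inserts the braid (4.2) into a link. ∎

## 5. The relative Homflypt skein module of a cusped hyperbolic manifold

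Compactify $N$ by adding its boundary tori $\Sigma$. Let $X$ have $a_T$ points of each sign on the torus $T\subset\Sigma$. Tangles in the collar make $\bar S(N,X)$ a module over $B_X=\bigotimes_TB_{a_T}$.

### 5.1. Standard tangles

Let $\mathbf n$ be a system in which $a_T$ cords begin and $a_T$ cords end at each $T$. Let $\mu$ be a finite multiset of oriented closed geodesics. The cords and primitive oriented closed geodesics that occur form the *support* of $(\mathbf n,\mu)$. Their union is a finite graph $\Gamma$ with rays, and we put at least one vertex on each curve. Take a neighborhood of $\Gamma$ made of small balls about the vertices and thin tubes about the edges.

For each support, fix a perturbation of its curves into disjoint embedded framed curves which run parallel through the tubes. Replace each cord $c$ by $n_c$ parallel copies. Replace a primitive geodesic $\gamma$ by the pattern $A_{d_1}\cdots A_{d_j}$, where $\gamma^{d_1},\dots,\gamma^{d_j}$ are its powers in $\mu$. Join the ends to $X$ by a braid that keeps each cable together. The result is the *standard tangle* $L_{\mathbf n,\mu}$.

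A crossing slides from one end of a cable to the other, so $(\sigma'-\sigma'')L_{\mathbf n,\mu}=0$. Put
$$\Phi_{\mathbf n}=B_X\Big/\sum B_X(\sigma'-\sigma''),$$
and define $\Phi_{\mathbf n}^\circ$ in the same way from $B_X^\circ$. By (3.2) these are direct summands of $B_X$ and $B_X^\circ$.

**Theorem 3.** *Acting on the standard tangles gives an isomorphism $\bigoplus_{\mathbf n,\mu}\Phi_{\mathbf n}\to\bar S(N,X)$. In particular, $\bar S(N,X)$ is a projective $B_X$-module.*

### 5.2. Surjectivity

Let $V\subset S^\circ(N,X)$ be spanned by the degenerate tangles and the tangles $\tau L_{\mathbf n,\mu}$, with $\tau$ in the collar. We show that $V$ is the whole module. We allow the ends of a tangle to lie anywhere on their tori. A braid moves them to $X$, and membership in $V$ does not depend on this braid.

Choose disjoint closed cusp neighborhoods. Let $N_h$ be obtained by removing the points at depth greater than $h$ in them. If $L$ has $m$ arcs whose ends are vertical rays, put
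$$|L|=\operatorname{length}(L\cap N_h)-2mh\qquad(h\gg0).$$
The same formula defines $|\mathbf n,\mu|$ for the unperturbed geodesics. Each cord contributes a positive amount, and only finitely many pairs $(\mathbf n,\mu)$ have length below a given bound.

**Lemma 5.1.** *Suppose that $N_{h_1}$ contains $\Gamma$, except for terminal rays, in its interior. Let $L$ be vertical outside $N_{h_1}$ and sufficiently $C^1$-close to $(\mathbf n,\mu)$ inside it. Modulo $V$, the tangle $L$ is an $\mathcal O$-linear combination of tangles $L'$ with $|L'|<|\mathbf n,\mu|$.*

*Proof.* Comb the braiding in the tubes into the balls. The relative skein module of a ball is finitely generated, and modulo $z$ it is spanned by the matchings of the endpoints. By Nakayama's lemma it is spanned by any choice of one tangle of arcs for each matching.

Call a matching *straight* if each strand continues along its geodesic. For a straight matching, choose the cable of the fixed perturbation with permutation braids inserted. For any other matching, choose slightly perturbed geodesic segments. At least one of these cuts a corner or removes a reversal. This saves an amount of length bounded below in terms of $\Gamma$ and the radius of the ball. On the other hand, the tangles for straight matchings can be contracted toward $\Gamma$, so that their excess length tends to zero as $L$ approaches $\Gamma$.

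Expand $L$ in all the balls. A term containing a matching that is not straight has length $<|\mathbf n,\mu|$. Every other term is a cable of the fixed perturbation with braids inserted. Slide the braids on the cords into the collar, and expand the closed braids into monomials as in section 3.1. The result lies in $V$. ∎

Let $\ell_0<\ell_1<\cdots$ be the values of $|\mathbf n,\mu|$. We prove by induction on $j$ that $|L|<\ell_j$ implies $L\in V$.

Choose $h_1$ as in Lemma 5.1 for all pairs of length $<\ell_j$. Take $h$ much larger than $h_1$, with $2h>\ell_j$ and $L$ vertical outside $N_h$. We verify the hypothesis of Lemma 2.1 in $N_h$ for the bound $2mh+\ell_j$.

The universal cover of each component of $N_h$ is CAT(0) in its path metric [BH, Theorem II.11.27]. Its boundary horospheres are convex, by nearest point projection to the horoballs. So a tangle of length $<2mh+\ell_j$ is homotopic, within this bound, to a union of geodesics of $N_h$ and points. We perturb this union to a tangle, replacing the points by small circles.

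If some arc is peripheral, its geodesic lies in $\partial N_h$. Push this arc less far into the interior than all the other curves. The resulting tangle is degenerate.

Suppose that no arc is peripheral. An *excursion* is a geodesic segment in the interior of $N_h$ with both ends on the boundary. Horoballs are convex, so a lift of an excursion joins two distinct horoballs. It thus determines a cord $c$, and has length at least $2h+|c|$. Each of the $m$ arcs contains an excursion. By the length bound, each contains exactly one, and the closed components contain none. So every closed component is a point, lies in $\partial N_h$, or is a closed hyperbolic geodesic. The cords and closed hyperbolic geodesics form a pair with $|\mathbf n,\mu|<\ell_j$.

As $h\to\infty$, the two horoballs of an excursion shrink to the ideal endpoints of its cord. Hence, for large $h$, the excursion is as $C^1$-close as we wish to the cord in $N_{h_1}$. This is uniform, since only finitely many cords occur. Up to a power of $\delta$, the perturbed tangle is therefore $\tau L_1$, where $\tau$ lies in the collar and Lemma 5.1 applies to $L_1$. By that lemma and the induction hypothesis, it lies in $V$. For $j=0$ this case does not arise.

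Lemma 2.1 now gives $L\in V$. Since $\ell_j\to\infty$, the map in Theorem 3 is onto.

### 5.3. Injectivity

Let $U=\bigoplus_{\mathbf n,\mu}\Phi^\circ_{\mathbf n}$, with generators $e_{\mathbf n,\mu}$. It is $\mathcal O$-free by (4.5). We construct compatible maps $f_n:\bar S^\circ(N,X)\to U/z^nU$ such that
$$f_n(\tau L_{\mathbf n,\mu})=\tau e_{\mathbf n,\mu}\quad\text{for every tangle $\tau:X\to X$ in the collar.} \tag{5.1}$$

Given $f_n$, consider the pairs $(\tau L_{\mathbf n,\mu},\tau e_{\mathbf n,\mu})$ with $\tau$ essential. Every essential homotopy class occurs, and it determines $\mathbf n$ and $\mu$.

The stabilizers of two distinct horoballs intersect trivially. So a homotopy class of nonperipheral arcs determines the homotopy classes of the two collar paths attached to its cord. For the same reason, a homotopy between nontrivial loops of the collar can be deformed into the collar. Hence any homotopy between our tangles deforms into a composite of moves of three kinds:

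1. a homotopy of $\tau$ in the collar;
2. an isotopy sliding a crossing along a cable, which accounts for permutations of the copies of a cord;
3. a self-homotopy of the closed components of $L_{\mathbf n,\mu}$.

Moves of the first kind preserve the lifts by (5.1), since $\tau_+e-\tau_-e=z\tau_0e$. Those of the second kind preserve them by the definition of $\Phi_{\mathbf n}^\circ$. Those of the third kind have no monodromy, since $C(g)/\langle g\rangle$ is finite for loxodromic $g$.

Lemma 2.3 gives $f_{n+1}$. The difference of the two sides of (5.1) for $f_{n+1}$ is linear in $\tau$ and killed by $z$. It vanishes for essential $\tau$ and for degenerate $\tau$, and these span modulo $z$. So (5.1) holds for $f_{n+1}$.

As in Lemma 4.3, the limit of the $f_n$ shows that $U\otimes k\to\bar S(N,X)$ is injective. This proves Theorem 3. ∎

## 6. Proof of Theorem 2

Write $M=G\cup_\Sigma N$, where $G$ is a regular neighborhood of $\mathcal T\cup\partial M$. Let $\mathcal D$ be the skein category of $\Sigma$. The gluing formula for skein modules ([Wa]; see [GJS, Theorem 2.5]) states that
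$$S(M)=S(G,-)\otimes_{\mathcal D}S(N,-). \tag{6.1}$$

The category $\mathcal D$ is a tensor product of copies of $\mathcal C$ and $\mathcal C^{op}$. In the opposite factors we exchange the roles of $u$ and $u^*$. By Theorem 1(i) we need only the objects $X_{\mathbf a}$, where $\mathbf a$ has one entry for each torus of $\Sigma$. Order these tuples entrywise, and define $B_{\mathbf a}$ and $\mathcal U(\mathbf i,\mathbf a)$ factor by factor.

For a left $\mathcal D$-module $E$, let $\bar E_{\mathbf i}$ be the quotient of $E(X_{\mathbf i})$ by the images of all morphisms from smaller objects. It is a $B_{\mathbf i}$-module. Choose a linear lift $\tilde E_{\mathbf i}\subset E(X_{\mathbf i})$ of it. By (4.3) and induction on $\mathbf i$,
$$\operatorname{Hom}(X_{\mathbf i},X_{\mathbf a})\,E(X_{\mathbf i})=\sum_{\mathbf j\le\mathbf i}\ \sum_{u\in\mathcal U(\mathbf j,\mathbf a)}u\,\tilde E_{\mathbf j}. \tag{6.2}$$
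In particular, each element of $E(X_{\mathbf a})$ can be written as $\sum u\,y_u$, with $y_u$ in the appropriate $\tilde E_{\mathbf j}$. We say that $E$ has *unique expansions* if the $y_u$ are always unique. For right modules we use $u^*$ instead.

The next lemma adapts the Gram matrix argument familiar from Brauer algebras. For the corresponding triangular structure over the disc, see [Br].

**Lemma 6.1.** *If every $\bar E_{\mathbf i}$ is projective over $B_{\mathbf i}$, then $E$ has unique expansions. The same holds for right modules.*

*Proof.* Suppose that $\sum u\,y_u=0$ in $E(X_{\mathbf a})$ is a nontrivial relation. Let $\mathbf i$ be maximal among the indices that occur, and let $u_1,\dots,u_p$ be the diagrams of $\mathcal U(\mathbf i,\mathbf a)$ that occur. Apply $u_\alpha^*$ and project to $\bar E_{\mathbf i}$. A term with another index is smaller than $\mathbf i$ in some entry, so it vanishes. We get
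$$\sum_{\gamma}(u_\alpha^*u_\gamma)\,y_{u_\gamma}=0\qquad(1\le\alpha\le p).$$
Since $\bar E_{\mathbf i}$ embeds in a free module, it suffices to show that the matrix $(u_\alpha^*u_\gamma)$ is injective on $B_{\mathbf i}^p$. By (4.5) it suffices to show this on $(B_{\mathbf i}^\circ/zB_{\mathbf i}^\circ)^p$.

Let $t$ be the number of cups in each $u_\alpha$. The tangle $u_\alpha^*u_\gamma$ has at most $t$ null-homotopic circles. Equality forces the pairings and their classes to agree, so that $\alpha=\gamma$, and the remaining arcs are then homotopic to the identity. Modulo $z$, the matrix is thus $(-\nu)^t$ times the identity, plus lower powers of $\nu$ with coefficients in $B_{\mathbf i}^{\mathbb Q}$. Clearing denominators and comparing the highest powers of $\nu$ shows that it is injective. The proof for right modules is the same. ∎

Let $\Delta_{\mathbf i}$ be the quotient of $\operatorname{Hom}(X_{\mathbf i},-)$ by the submodule $J_{\mathbf i}$ spanned by the morphisms that factor through smaller objects. It carries a right action of $B_{\mathbf i}$. Choose linear lifts $\tilde B_i\subset\operatorname{End}(X_i)$ of $B_i$.

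**Proposition 6.2.** *Composition gives an isomorphism*
$$\bigoplus_{i\le a,b}\ \bigoplus_{u\in\mathcal U(i,a),\ u'\in\mathcal U(i,b)}\tilde B_i\longrightarrow\operatorname{Hom}_{\mathcal C}(X_b,X_a),\qquad y\mapsto u\,y\,u'^* .$$

*Proof.* The only nonzero quotient $\bar E_j$ of the left module $E=\Delta_i$ is $\bar E_i=B_i$. By Lemma 6.1, $\Delta_i(X_a)$ is a free right $B_i$-module with basis $\mathcal U(i,a)$. But $\Delta_i(X_a)$ is the $i$th such quotient of the right module $\operatorname{Hom}(-,X_a)$. Apply Lemma 6.1 to that module. ∎

From now on let $E=S(N,-)$ and $E'=S(G,-)$. By Theorem 3 and Lemma 6.1, $E$ has unique expansions. By Proposition 6.2, so does $E'$. The quotient $\bar E'_{\mathbf i}$ vanishes unless $\mathbf i$ has the same entry $a_j$ on both sides of each $T_j$, and has entry $0$ next to $\partial M$. In that case
$$\bar E'_{\mathbf i}=\bigotimes_jB_{a_j}\otimes\bigotimes_{T\subset\partial M}B_0. \tag{6.3}$$

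**Lemma 6.3.** *$E'\otimes_{\mathcal D}\Delta_{\mathbf i}=\bar E'_{\mathbf i}$ and $\operatorname{Tor}_1^{\mathcal D}(E',\Delta_{\mathbf i})=0$.*

*Proof.* Since $\operatorname{Hom}(X_{\mathbf i},-)$ is projective, these spaces are the cokernel and kernel of
$$E'\otimes_{\mathcal D}J_{\mathbf i}\longrightarrow E'(X_{\mathbf i}).$$
The cokernel is $\bar E'_{\mathbf i}$ by definition. The induction that gave (6.2) shows that the source is spanned by the elements $y\otimes u^*$, with $\mathbf j<\mathbf i$, $y\in\tilde E'_{\mathbf j}$ and $u\in\mathcal U(\mathbf j,\mathbf i)$. Since $E'$ has unique expansions, the map is injective. ∎

*Proof of Theorem 2.* List the tuples as $\mathbf i_1,\mathbf i_2,\dots$, in nondecreasing order of the sum of their entries. Let $E^p\subset E$ be the submodule generated by the values of $E$ on the first $p$ objects. For $\mathbf i=\mathbf i_p$, composition gives a surjection
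$$\Delta_{\mathbf i}\otimes_{B_{\mathbf i}}\bar E_{\mathbf i}\longrightarrow E^p/E^{p-1}.$$
The source is spanned by the elements $u\otimes y$. By (6.2) and the uniqueness of expansions in $E$, the map is an isomorphism.

Since $\bar E_{\mathbf i}$ is projective, $E^p/E^{p-1}$ is a summand of a sum of copies of $\Delta_{\mathbf i}$. Lemma 6.3 gives exact sequences
$$0\to E'\otimes_{\mathcal D}E^{p-1}\to E'\otimes_{\mathcal D}E^{p}\to\bar E'_{\mathbf i}\otimes_{B_{\mathbf i}}\bar E_{\mathbf i}\to0 .$$
By (6.1) these subspaces exhaust $S(M)$. A link meeting $\mathcal T$ in $m$ points can be made to meet $\Sigma$ in $2m$ points. Conversely, by (6.3), each quotient with entry sum $2m$ is spanned by such links. So the tuples with sum at most $2m$ give exactly $F_m$.

By Theorem 3, the last term of the exact sequence is
$$\bigoplus_{\mathbf n,\mu}\ \bar E'_{\mathbf i}\Big/\sum\bar E'_{\mathbf i}(\sigma'-\sigma'').$$
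By (6.3) only balanced systems contribute. The links $A_{\mathbf g}$ miss $D\times I$, so they commute with the crossings $\sigma'$ and $\sigma''$. By Theorem 1(ii), each summand is therefore a sum of copies of $W(\mathbf n)$, one for each choice of a multiset $\mathbf g$ on every torus of $\mathcal T\cup\partial M$. These choices, together with $\mu$, are the monomials in $\Pi$. ∎

*Proof of Corollary 1.* Theorem 2 gives a basis of links for $S(M')$. With the same choices of standard tangles and braids, it is part of the basis for $S(M)$.

For the second assertion, choose on each side of $T_1$ a cord from that cusp to itself, and give both cords multiplicity $a$. This system is balanced, and $W(\mathbf n)\neq0$ by Proposition 1.1. So $F_{2a}\ne F_{2a-1}$ for every $a$. ∎

*Proof of Corollary 3.* The relations of [GZ1] are $x^{-1}L_+-xL_-=zL_0$, a factor $xv^{-1}$ for a positive twist, and the same unknot relation as ours. A framed link $L$ in a torsion homology class has a rational linking number $\lambda(L)$ with its push-off. Its residue modulo $\mathbb Z$ depends only on the class; fix a representative $\lambda_0$.

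We have $\lambda(L_\pm)=\lambda(L_0)\pm1$, and a positive twist raises $\lambda$ by one. So the substitution $L\mapsto x^{\lambda(L)-\lambda_0}L$ turns those relations into the relations of Definition 1. The unframed module is the case $x=v$. ∎

## References

[BH] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[Br] J. Brundan, *Representations of the oriented skein category*, arXiv:1712.08953.

[Ch] I. Cherednik, *Double affine Hecke algebras*, London Math. Soc. Lecture Note Ser. 319, 2005.

[Co] C. Cornwell, *A polynomial invariant for links in lens spaces*, arXiv:1002.1543.

[GM] B. Gabrovšek and M. Mroczkowski, *The HOMFLYPT skein module of the lens spaces $L_{p,1}$*, Topology Appl. 175 (2014).

[GZ1] P. Gilmer and J. Zhong, *On the Homflypt skein module of $S^1\times S^2$*, Math. Z. 237 (2001); arXiv:math/0007125.

[GZ2] P. Gilmer and J. Zhong, *The Homflypt skein module of a connected sum of 3-manifolds*, Algebr. Geom. Topol. 1 (2001), 605–625.

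[GJS] S. Gunningham, D. Jordan and P. Safronov, *The finiteness conjecture for skein modules*, Invent. Math. 232 (2023).

[GJV] S. Gunningham, D. Jordan and M. Vazirani, *Skeins on tori*, arXiv:2409.05613.

[HK] J. Hoste and M. Kidwell, *Dichromatic link invariants*, Trans. Amer. Math. Soc. 321 (1990).

[Ka] U. Kaiser, *HOMFLYPT skein theory, string topology and 2-categories*, arXiv:2005.00494.

[KL] E. Kalfagianni and X.-S. Lin, *The HOMFLY polynomial for links in rational homology 3-spheres*, Topology 38 (1999).

[Li] X.-S. Lin, *Finite type link invariants of 3-manifolds*, Topology 33 (1994), 45–71.

[M1] H. Morton, *Skein theory and the Murphy operators*, J. Knot Theory Ramifications 11 (2002), 475–492.

[M2] H. Morton, *Power sums and Homfly skein theory*, Geom. Topol. Monogr. 4 (2002), 235–244.

[MS] H. Morton and P. Samuelson, *DAHAs and skein theory*, arXiv:1909.11247.

[Ob] A. Oblomkov, *Double affine Hecke algebras and Calogero–Moser spaces*, Represent. Theory 8 (2004); arXiv:math/0303190.

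[Oh] T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, Geom. Topol. Monogr. 4; arXiv:math/0406190.

[Pr] J. Przytycki, *Skein module of links in a handlebody*, Topology '90, de Gruyter, 1992, 315–342.

[Tu] V. Turaev, *The Conway and Kauffman modules of a solid torus*, Zap. Nauchn. Sem. LOMI 167 (1988).

[Wa] K. Walker, *TQFTs*, notes, 2006.
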